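\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title{The Minimax Rate for Estimating the Differential Entropy of High-Dimensional Well-Conditioned Log-Concave Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The entropy of a $p$-dimensional Gaussian distribution can be estimated from $n$ observations with error of order $\sqrt{p/n}$. We determine what becomes of this rate without Gaussianity. Over all log-concave densities with condition number at most $\kappa$, where $\kappa$ is bounded and $p^{C}\le n\le e^{cp}$, the minimax error is of exact order
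\[
(\kappa-1)^2\,p\left(\frac{\log(p/\log n)}{\log n}\right)^2+\sqrt{\frac pn}.
\]
It is attained, without knowledge of $\kappa$ and in time polynomial in $n$, by correcting the log determinant of the sample covariance matrix with higher sample moments. For fixed $\kappa>1$, an error of $\varepsilon$ per coordinate takes $p^{\Theta(1/\sqrt\varepsilon)}$ observations, and a bounded total error takes $\exp(\Theta(\sqrt p\log p))$. The upper bound rests on a dimension-free, second-order polynomial approximation theorem, proved by a monotonicity argument along the Ornstein--Uhlenbeck flow.
\end{abstract}

\section{Introduction}

The differential entropy $\cH(f)=-\int f\log f$ of a density on $\R^p$ underlies mutual information, relative entropy and the likelihood of a fitted model. For a Gaussian density it is an affine function of the log determinant of the covariance matrix. Cai, Liang and Zhou \cite{CLZ} found the limiting law of the sample log determinant for all $p\le n$. They showed that, after a bias correction, it is asymptotically minimax when $p/n\to0$, with error of order $\sqrt{p/n}$. Other spectral functionals of the covariance matrix have since been treated in \cite{KV,Kol}.

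For a non-Gaussian distribution the log determinant gives only an upper bound on the entropy. Under log-concavity this bound is off by at most a constant per coordinate; that statement is equivalent to the slicing theorem \cite{BM,KL}. The gap does not shrink as the sample grows. Nonparametric estimators remove it, but their optimality theory concerns fixed dimension \cite{BSY,HJWW}, and the guarantees of \cite{GGNP} for Gaussian-smoothed distributions need exponentially many observations. Eldan \cite{Eldan} proved that polynomially many random points do not determine the volume of a convex body to within a constant factor, which is a lower bound for the entropy of uniform distributions. We know of no earlier minimax rate for entropy over a nonparametric class that is sharp in both $n$ and $p$ when $n$ is subexponential in $p$.

This paper obtains such a rate for the standard class of well-conditioned distributions. For $\kappa\ge1$, let $\cF_p(\kappa)$ consist of the densities $e^{-V}$ on $\R^p$ such that
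\begin{equation}\label{class}
\Sigma^{-1}\preceq\nabla^2V\preceq\kappa\,\Sigma^{-1}\quad\text{for some positive definite matrix }\Sigma .
\end{equation}
Hessian bounds are meant in the sense of convexity, so $V$ need only have a Lipschitz gradient. The class is affine invariant, and $\cF_p(1)$ is the Gaussian family of \cite{CLZ}. For $\kappa>1$ it is infinite-dimensional and imposes no sparsity, independence or low-dimensional structure. Put
\begin{equation}\label{K}
K=K(n,p)=\frac{\log n}{\log(p/\log n)} .
\end{equation}
Up to a constant factor, $K$ is the largest degree at which the number of monomials in $p$ variables is below $n$. We show that the minimax error over $\cF_p(\kappa)$ is of order
\begin{equation}\label{rate}
\frac{(\kappa-1)^2\,p}{K^2}+\sqrt{\frac pn},
\end{equation}
uniformly for $\kappa$ in a bounded interval and $p^C\le n\le e^{cp}$.

The estimator integrates a polynomial score-matching criterion \cite{Hyv} along a Gaussian diffusion. It is a variant of the moment-based estimator of Alghamdi and Calmon \cite{AC}, who proved consistency in fixed dimension. To control its bias in high dimension we need polynomial approximation in $L^2(\mu)$ for a measure $\mu$ with no product structure and no explicit orthogonal polynomials. Bizeul and Klartag \cite{BK} studied regression with such an approximation rate as a hypothesis, and noted that few quantitative multivariate results are available. We prove that the Gaussian rate holds for well-conditioned measures. We also prove a second-order version, which is what produces the exponent $2$ in \eqref{rate}.

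The approximation proof builds on the monotonicity of Rayleigh quotients under Gaussian convolution, due to Klartag and Putterman \cite{KP}, and on the frequency-function method for unique continuation \cite{Poon}. We apply these ideas to negative Sobolev norms, and read off the frequency at infinite time from the number of vanishing moments. The lower bound follows the general strategy of \cite{Eldan}, in which a random distribution is made to look like a fixed one. Our construction shears a Gaussian vector by a random map of high degree and then restores convexity.

Section \ref{approx.sec} presents the approximation theorem and deduces that low-order moments determine the entropy. Section \ref{est.sec} defines the estimator and gives the matching upper and lower bounds. Section \ref{disc.sec} discusses applications and limitations, and Section \ref{proof.sec} contains the proofs.

\section{Polynomial Approximation and Entropy from Moments}\label{approx.sec}

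Let $\cP_k$ be the space of polynomials on $\R^p$ of degree at most $k$, and $\cP_k^p$ the space of vector fields with components in $\cP_k$. We write $\|\cdot\|_\mu$ for the $L^2(\mu)$ norm. For vector- and tensor-valued functions the squares of all entries are summed.

\begin{theorem}[Dimension-Free Approximation]\label{approx.thm}
Let $\mu$ have density $e^{-V}$ with $aI\preceq\nabla^2V\preceq bI$, where $a>0$. Let $f$ be a $C^2$ function whose derivatives up to order two have polynomial growth. Then for every $k\ge1$,
\begin{align}
\min_{Q\in\cP_k}\|f-Q\|_\mu^2&\le\frac{\|\nabla f\|_\mu^2}{a(k+1)},\label{J1}\\
\min_{Q\in\cP_k}\|f-Q\|_\mu^2&\le\frac{\|\nabla^2f\|_\mu^2+\frac b4\|\nabla f\|_\mu^2}{a^2k(k+1)}.\label{J2}
\end{align}
\end{theorem}

Inequality \eqref{J1} is an equality for the standard Gaussian measure and a Hermite polynomial of degree $k+1$. Its case $k=1$ goes back to \cite{CFM}. Inequality \eqref{J2} does not follow by iterating \eqref{J1}, because a polynomial field that approximates $\nabla f$ need not be a gradient.

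Let $\gamma=\cN(0,I_p)$. Denote the Ornstein--Uhlenbeck semigroup and its generator by
\[
T_th(x)=\E\,h\big(e^{-t}x+\sqrt{1-e^{-2t}}\,Z\big),\qquad \cL=\Delta-x\cdot\nabla,
\]
where $Z\sim\gamma$. For $X\sim\mu$ independent of $Z$, let $\mu_t$ be the law of $e^{-t}X+\sqrt{1-e^{-2t}}Z$. Write its density as $e^{-V_t}$ and put $\xi_t(x)=\nabla V_t(x)-x$. De Bruijn's identity \cite{BGL} states that
\begin{equation}\label{debruijn}
\KL(\mu\|\gamma)=\int_0^\infty\|\xi_t\|_{\mu_t}^2\,dt .
\end{equation}
Define
\begin{equation}\label{Ik}
I_k(t;\mu)=\sup_{P\in\cP_k^p}\int\big(2\dv P-2x\cdot P-|P|^2\big)\,d\mu_t .
\end{equation}
This depends only on the moments of $\mu$ of order at most $2k$. Integration by parts gives $\int(\dv P-x\cdot P)\,d\mu_t=\int\xi_t\cdot P\,d\mu_t$. So $I_k(t;\mu)$ is the squared norm of the orthogonal projection of $\xi_t$ onto $\cP_k^p$.

\begin{theorem}[Entropy from Moments]\label{moment.thm}
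If $b^{-1}I\preceq\nabla^2V\preceq bI$, then for every $k\ge1$,
\[
0\le\KL(\mu\|\gamma)-\int_0^\infty I_k(t;\mu)\,dt\le\frac{b^4(b-1)^2\,p}{2k(k+1)} .
\]
\end{theorem}

Thus, in every dimension, the moments of order up to $2k$ determine the entropy per coordinate to within $O(k^{-2})$.

\section{Estimation of the Differential Entropy}\label{est.sec}

Let $X_1,\dots,X_n$ be independent with density $f\in\cF_p(\kappa)$. Let $\bar X$ be the sample mean and $\hat\Sigma$ the sample covariance matrix with divisor $n$. Let $\hat\mu$ be the empirical distribution of the standardized observations $\hat\Sigma^{-1/2}(X_i-\bar X)$. With $k=\lfloor c_0K\rfloor$ for a small absolute constant $c_0$, set
\begin{equation}\label{estimator}
\hat\cH=\frac p2\log(2\pi e)+\frac12\log\det\hat\Sigma-\frac1n\sum_{j=1}^{n^2}I_k\Big(\frac jn;\hat\mu\Big).
\end{equation}
The first two terms are the Gaussian plug-in estimator. The last is a Riemann sum for the integral in Theorem \ref{moment.thm}.

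In the range of $n$ considered below, each summand is the maximum of a concave quadratic function of at most $n$ variables, whose coefficients are explicit in the sample moments. Hence $\hat\cH$ is computed by linear algebra in $n^{O(1)}$ real arithmetic operations. It does not involve $\kappa$ or $\Sigma$.

\subsection{Upper Bound}

\begin{theorem}[Upper Bound]\label{upper.thm}
There are absolute constants $c_0,c_1>0$ with the following property. For each $\kappa_0\ge1$ there are constants $C,C_1$ such that, if $1\le\kappa\le\kappa_0$, $p\ge2$ and $p^{C_1}\le n\le e^{c_1p}$, then for all $x\ge1$,
\[
\sup_{f\in\cF_p(\kappa)}\PP_f\left(|\hat\cH-\cH(f)|>C\Big(\frac{(\kappa-1)^2p}{K^2}+x\sqrt{\frac pn}\Big)\right)\le\frac1{x^2}+n^{-0.09}.
\]
\end{theorem}

\begin{remark}
For $f=\cN(m,\Sigma)$ the proof gives
\[
\hat\cH-\cH(f)=\frac1{2n}\sum_{i=1}^n\big(|\Sigma^{-1/2}(X_i-m)|^2-p\big)+O_P(n^{-3/4}).
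\]
The leading term has variance $p/(2n)$, the sharp minimax value found in \cite{CLZ}. To first order, the correction therefore costs nothing when the data are Gaussian.
\end{remark}

\subsection{Optimality}

\begin{theorem}[Minimax Lower Bound]\label{lower.thm}
There are absolute constants $c,c_1>0$ such that, for all $\kappa\ge1$ and $2\le p\le n\le e^{c_1p}$, every estimator $\tilde\cH$ satisfies
\[
\sup_{f\in\cF_p(\kappa)}\PP_f\left(|\tilde\cH-\cH(f)|\ge c\Big(\frac{(1-1/\kappa)^2p}{K^2}+\sqrt{\frac pn}\Big)\right)\ge\frac13 .
\]
\end{theorem}

Let $r_{n,p}(\kappa)$ be the infimum of all $r$ for which some estimator has error at most $r$ with probability at least $3/4$, for every $f\in\cF_p(\kappa)$. It is nonincreasing in $n$. Also, $K$ is increasing in $n$, and $K\asymp\log n/\log p$ when $\log n\le p^{0.9}$. The two theorems therefore give the following.

\begin{corollary}[Optimal Rate]
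In the range of Theorem \ref{upper.thm}, $r_{n,p}(\kappa)$ is of order \eqref{rate}, with constants depending only on $\kappa_0$. For fixed $\kappa>1$ and $p\to\infty$:
\begin{enumerate}
\item[(a)] $r_{n,p}(\kappa)/p\to0$ if and only if $\log n/\log p\to\infty$;
\item[(b)] $r_{n,p}(\kappa)\to0$ if and only if $\log n/(\sqrt p\log p)\to\infty$;
\item[(c)] for $1/p\le\varepsilon\le\varepsilon_0(\kappa)$, the smallest $n$ with $r_{n,p}(\kappa)\le\varepsilon p$ is $p^{\Theta(1/\sqrt\varepsilon)}$.
\end{enumerate}
\end{corollary}

For Gaussian data, the condition corresponding to (b) is $n/p\to\infty$ \cite{CLZ}. Any fixed enlargement of the condition number raises the requirement to $\log n\gg\sqrt p\log p$.

\section{Discussions}\label{disc.sec}

The marginals of a density in $\cF_p(\kappa)$ satisfy \eqref{class} with the same $\kappa$. They can be padded back to dimension $p$ with independent Gaussian coordinates. Hence the mutual information between any two blocks of coordinates can be estimated with error of order at most \eqref{rate}.

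Next, suppose only that $\nabla^2V\succeq aI$, so that $X$ may have a nonsmooth density or be confined to an unknown convex set. Then $X+\sigma Z$ has condition number at most $1+1/(a\sigma^2)$. Adding noise to the data therefore gives an estimator of the mutual information $I(X;X+\sigma Z)$, the target in \cite{GGNP}. For fixed $a$ and $\sigma$ it has error $\varepsilon p$ with $p^{O(1/\sqrt\varepsilon)}$ observations and operations.

One of the two hypotheses in the proof of Theorem \ref{lower.thm} is exactly Gaussian. The proof shows that $n$ observations cannot rule out a well-conditioned alternative whose entropy is smaller by order $p/K^2$. A test of normality cannot, therefore, justify a confidence interval of the parametric length.

We have not determined the optimal dependence on $\kappa$ as $\kappa\to\infty$, nor the rate for $n<p^{C_1}$ or $n>e^{c_1p}$. The lower bound applies to the class of all log-concave densities, but the upper bound uses both inequalities in \eqref{class}.

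\section{Proofs}\label{proof.sec}

We first collect standard facts; see \cite{BGL}. Suppose $\mu$ has density $e^{-V}$ with $aI\preceq\nabla^2V\preceq bI$. Then $\mu$ satisfies the Poincar\'e inequality $\Var_\mu(h)\le a^{-1}\|\nabla h\|_\mu^2$. Together with the Cram\'er--Rao inequality this gives $b^{-1}I\preceq\Cov(\mu)\preceq a^{-1}I$. If $V$ is smooth, the operator $L=\Delta-\nabla V\cdot\nabla$ is self-adjoint in $L^2(\mu)$, and on its domain Bochner's formula gives
\begin{equation}\label{bochner}
\|Lh\|_\mu^2\ge\|\nabla^2h\|_\mu^2+a\|\nabla h\|_\mu^2 .
\end{equation}

\begin{lemma}\label{flow.lem}
If $aI\preceq\nabla^2V\preceq bI$, then $a_tI\preceq\nabla^2V_t\preceq b_tI$, where
\[
a_t^{-1}=e^{-2t}a^{-1}+1-e^{-2t},\qquad b_t^{-1}=e^{-2t}b^{-1}+1-e^{-2t}.
\]
For $t>0$, each derivative of $V_t$ of order at least two is bounded.
\end{lemma}

\begin{proof}
Put $s=1-e^{-2t}$ and $\tau=e^{-2t}/s$, and let $X_t=e^{-t}X+\sqrt sZ$. Then
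\[
\nabla^2V_t(y)=s^{-1}\big(I-\tau\Cov(X\mid X_t=y)\big).
\]
The conditional law of $X$ has a potential with Hessian between $(a+\tau)I$ and $(b+\tau)I$. The covariance bounds above give the first claim. Higher derivatives of $V_t$ are multiples of the cumulants of this strongly log-concave conditional law, and these are bounded uniformly in $y$.
\end{proof}

We also use two published results.

\begin{lemma}[{\cite[Theorem 7]{CW}}]\label{CW.lem}
There is an absolute constant $C_0\ge1$ such that $\|Q\|_{L^4(\mu)}\le C_0^k\|Q\|_{L^2(\mu)}$ for every log-concave probability measure $\mu$ and every $Q\in\cP_k$.
\end{lemma}

\begin{lemma}[\cite{Wells,ALM}]\label{ext.lem}
Let $E\subset\R^N$, $U:E\to\R$ and $J:E\to\R^N$. Suppose that for all $z,z'\in E$,
\[
|U(z)-U(z')-J(z')\cdot(z-z')|\le M|z-z'|^2,\qquad|J(z)-J(z')|\le M|z-z'| .
\]
Then $U$ extends to a function on $\R^N$ whose gradient equals $J$ on $E$ and is $CM$-Lipschitz. The constant $C$ is absolute.
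\end{lemma}

\subsection{Proof of Theorem \ref{approx.thm}}

\emph{Step 1: Reduction.} By rescaling, we may suppose $I\preceq\nabla^2V\preceq\kappa I$. Mollify $V-|x|^2/2$ at scale $1/R$ and multiply it by $\chi(R^{-1}\log|x|)$. Here $\chi:\R\to[0,1]$ is smooth, equals $1$ on $(-\infty,1]$ and vanishes on $[2,\infty)$.

The function being cut off is $O(1+|x|^2)$ and its gradient is $O(1+|x|)$. So the derivatives of the cutoff contribute $O(1/R)$ to the Hessian. As $R\to\infty$, the resulting normalized densities converge pointwise to $e^{-V}$ and are dominated by a multiple of $e^{-|x|^2/4}$. Both sides of \eqref{J1} and \eqref{J2} therefore converge.

It thus suffices to treat $\mu=\rho\gamma$, where $\rho$ is smooth, positive and constant outside a compact set. The Hessian bounds are now $a<1<b$, and we let $(a,b)\to(1,\kappa)$ at the end. We have $\mu_t=\rho_t\gamma$ with $\rho_t=T_t\rho$. The functions $\rho_t$, $1/\rho_t$, $\nabla\rho_t$ and $\cL\rho_t$ are uniformly bounded, and $t\mapsto\rho_t$ is $C^1$ in the supremum norm. In particular, all the $\mu_t$ have the same Sobolev spaces as $\gamma$.

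Write $\langle\cdot,\cdot\rangle_t$ and $\|\cdot\|_t$ for the inner product and norm of $L^2(\mu_t)$. Put
\[
\omega_t=\frac{b_t-a_t}2,\qquad\lambda_t=2\int_t^\infty\omega_s^2\,ds>0 .
\]
Direct integration gives
\begin{equation}\label{integrals}
\int_0^\infty2(1-a_t)\,dt=\log\frac1a,\qquad\lim_{(a,b)\to(1,\kappa)}\lambda_0=\frac{\kappa-1-\log\kappa}4\le\frac\kappa4 .
\end{equation}

\emph{Step 2: Three dual norms.} Fix $g\in L^2(\mu)$ with $\|g\|_\mu=1$ that is orthogonal to $\cP_k$. Let $w_t=T_t(g\rho)$ and $\nu_t(\varphi)=\int\varphi w_t\,d\gamma$. Define
\begin{align*}
A_0(t)&=\sup_\varphi\{2\nu_t(\varphi)-\|\varphi\|_t^2\},\\
A_1(t)&=\sup_\varphi\{2\nu_t(\varphi)-\|\nabla\varphi\|_t^2\},\\
A_2(t)&=\sup_\varphi\{2\nu_t(\varphi)-\|\nabla^2\varphi\|_t^2-\lambda_t\|\nabla\varphi\|_t^2\}.
\end{align*}
These are positive, and $A_0(0)=1$. The Hermite expansion of $g\rho$ starts at degree $k+1$ or higher, so $\nu_t$ annihilates affine functions. The Gaussian Poincar\'e inequality then gives
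\begin{equation}\label{decay}
A_1(t)+A_2(t)\le C\|w_t\|_\gamma^2\le C'e^{-2(k+1)t}.
\end{equation}
The constants here may depend on $\rho$; only the exponent will matter.

Let $\varphi_0,\varphi_1,\varphi_2$ be the maximizers at a time $t>0$, and put $v=\nabla\varphi_1$ and $u=\nabla\varphi_2$. For all test functions $\psi$ in the appropriate Sobolev spaces,
\begin{equation}\label{EL}
\nu_t(\psi)=\langle\varphi_0,\psi\rangle_t=\langle v,\nabla\psi\rangle_t=\langle\nabla u,\nabla^2\psi\rangle_t+\lambda_t\langle u,\nabla\psi\rangle_t .
\end{equation}
In particular, $A_0=\|\varphi_0\|_t^2$, $A_1=\|v\|_t^2$ and $A_2=\|\nabla u\|_t^2+\lambda_t\|u\|_t^2$. The function $\varphi_0=w_t/\rho_t$ has a square-integrable gradient. With $L=\Delta-\nabla V_t\cdot\nabla$ we have $-L\varphi_1=\varphi_0$, so \eqref{bochner} yields
\begin{equation}\label{reg1}
\|\nabla v\|_t^2\le A_0-a_tA_1 .
\end{equation}

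We need the analogous bound for $u$. Let $\Pi$ be the orthogonal projection of $L^2(\mu_t;\R^p)$ onto the closed subspace of gradient fields, and write $H=\nabla^2V_t$. Since $H$ is bounded, $-L+H$ is self-adjoint on the domain of $L$ acting componentwise. It commutes with $\Pi$, because $(-L+H)\nabla\varphi=-\nabla L\varphi$.

By \eqref{EL}, $u$ is a weak solution, within the gradient fields, of $(\lambda_t-L+H)u=v+\Pi(Hu)$. Hence $u$ lies in the domain of $L$, and
\[
(\lambda_t-L)u=v-(I-\Pi)(Hu).
\]
The two terms on the right are orthogonal. Since $(I-\Pi)u=0$, we may replace $H$ by $H-\frac12(a_t+b_t)I$ in the second term, which therefore has norm at most $\omega_t\|u\|_t$. Put $x_j=\|\nabla^ju\|_t^2$. Expanding $\|(\lambda_t-L)u\|_t^2$ and applying \eqref{bochner} to each component of $u$ gives
\[
\lambda_t^2x_0+2\lambda_tx_1+x_2+a_tx_1\le A_1+\omega_t^2x_0 .
\]
Equivalently,
\begin{equation}\label{reg2}
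x_2+\lambda_tx_1\le A_1-\lambda_tA_2-a_tx_1+\omega_t^2x_0 .
\end{equation}

\emph{Step 3: Derivatives.} Each $A_i$ has the form $\sup_\varphi\{2\nu_t(\varphi)-\sum_jc_j(t)\|\nabla^j\varphi\|_t^2\}$. The quadratic forms are coercive on fixed Hilbert spaces, taken modulo constants for $i=1,2$, and are $C^1$ in $t$. So $A_i$ is continuous on $[0,\infty)$ and $C^1$ on $(0,\infty)$, and it can be differentiated with the maximizer held fixed. With $\tau_j=\nabla^j\varphi_i$,
\[
A_i'=2\int\varphi_i\,\cL w_t\,d\gamma-\sum_jc_j\int|\tau_j|^2\cL\rho_t\,d\gamma-\sum_jc_j'\|\tau_j\|_t^2 .
\]
For a polynomial $\psi$, \eqref{EL} and the identity $\nabla^j\cL=(\cL-j)\nabla^j$ give
\[
\int\psi\,\cL w_t\,d\gamma=\nu_t(\cL\psi)=-\sum_jc_j\Big[\int\nabla(\rho_t\tau_j)\cdot\nabla^{j+1}\psi\,d\gamma+j\langle\tau_j,\nabla^j\psi\rangle_t\Big].
\]
By Step 2, $\varphi_i$ has $i+1$ square-integrable derivatives. The equality of the outer expressions thus extends by density to $\psi=\varphi_i$. Also, $\int|\tau_j|^2\cL\rho_t\,d\gamma=-\int\nabla|\tau_j|^2\cdot\nabla\rho_t\,d\gamma$. The terms containing $\nabla\rho_t$ cancel, leaving
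\begin{equation}\label{deriv}
\begin{aligned}
A_0'&=-2\|\nabla\varphi_0\|_t^2,\qquad A_1'=-2A_1-2\|\nabla v\|_t^2,\\
A_2'&=-4x_1-2x_2-2\lambda_t(x_0+x_1)+2\omega_t^2x_0 .
\end{aligned}
\end{equation}

\emph{Step 4: The first frequency.} Let $r_1=A_0/A_1$. Taking $\psi=\varphi_0$ in \eqref{EL} gives $A_0^2\le A_1\|\nabla\varphi_0\|_t^2$. Together with \eqref{reg1} and \eqref{deriv}, this implies
\[
(\log A_0)'\le-2r_1,\qquad(\log A_1)'\ge-2r_1-2(1-a_t).
\]
Subtracting, $(\log r_1)'\le2(1-a_t)$. By \eqref{integrals}, $r_1(t)\le r_1(0)/a$ for all $t$. The second inequality now gives $A_1(t)\ge aA_1(0)e^{-2tr_1(0)/a}$. Comparing with \eqref{decay} as $t\to\infty$, we get $r_1(0)\ge a(k+1)$. That is,
\begin{equation}\label{A1}
A_1(0)\le\frac1{a(k+1)} .
\end{equation}

\emph{Step 5: The second frequency.} Let $r_2=A_1/A_2$. Taking $\psi=\varphi_1$ in \eqref{EL} gives $A_1^2\le A_2(\|\nabla v\|_t^2+\lambda_tA_1)$. Hence
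\[
(\log A_1)'\le-2-2r_2+2\lambda_t .
\]
Insert \eqref{reg2} into \eqref{deriv}. The terms $\omega_t^2x_0$ cancel, which is the reason for the choice of $\lambda_t$. Since $a_t\le1$, we obtain
\[
A_2'\ge-2A_1+2\lambda_tA_2-2(2-a_t)x_1-2\lambda_tx_0\ge-2A_1+2\lambda_tA_2-2(2-a_t)A_2 .
\]
Therefore $(\log r_2)'\le2(1-a_t)$, and $r_2(t)\le r_2(0)/a$. It follows that $A_2(t)\ge aA_2(0)e^{-2t(1+r_2(0)/a)}$. By \eqref{decay}, $r_2(0)\ge ak$, and so
\begin{equation}\label{A2}
A_2(0)\le\frac1{a^2k(k+1)} .
\end{equation}

By the definitions of $A_1$ and $A_2$, the quantity $(\int fg\,d\mu)^2$ is at most $A_1(0)\|\nabla f\|_\mu^2$, and also at most $A_2(0)(\|\nabla^2f\|_\mu^2+\lambda_0\|\nabla f\|_\mu^2)$. Its supremum over $g$ is $\min_{Q\in\cP_k}\|f-Q\|_\mu^2$. The theorem follows from \eqref{A1}, \eqref{A2} and \eqref{integrals} on letting $(a,b)\to(1,\kappa)$. \qed

\subsection{Proof of Theorem \ref{moment.thm}}

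Let $W_t=\nabla\xi_t=\nabla^2V_t-I$. By Lemma \ref{flow.lem}, $b^{-1}I\preceq I+W_t\preceq bI$, so $\|W_t\|_{\mu_t}^2\le(b-1)^2p$. The function $U_t=-\log(d\mu_t/d\gamma)$ satisfies $\partial_tU_t=\cL U_t-|\nabla U_t|^2$, and $\nabla U_t=\xi_t$. Differentiating twice in space gives
\[
\partial_tW_t=\cL W_t-2W_t-2W_t^2-2(\xi_t\cdot\nabla)W_t .
\]
We have $\frac d{dt}\int F_t\,d\mu_t=\int(\partial_tF_t+\cL F_t)\,d\mu_t$, and $L=\cL-\xi_t\cdot\nabla$ is symmetric in $L^2(\mu_t)$. Thus, for $t>0$,
\begin{align*}
\frac d{dt}\|W_t\|_{\mu_t}^2&=\int\big(4W_t\cdot LW_t+2|\nabla W_t|^2-4\tr(W_t^2(I+W_t))\big)\,d\mu_t\\
&\le-2\|\nabla W_t\|_{\mu_t}^2-\frac4b\|W_t\|_{\mu_t}^2 .
\end{align*}
The integrations by parts are justified by Lemma \ref{flow.lem}. Consequently,
\begin{equation}\label{energy}
\int_0^\infty\Big(2\|\nabla W_t\|_{\mu_t}^2+\frac4b\|W_t\|_{\mu_t}^2\Big)dt\le(b-1)^2p .
\end{equation}
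Apply \eqref{J2} under $\mu_t$ to each component of $\xi_t$ and sum over the components:
\[
0\le\|\xi_t\|_{\mu_t}^2-I_k(t;\mu)\le\frac{b^2}{k(k+1)}\Big(\|\nabla W_t\|_{\mu_t}^2+\frac b4\|W_t\|_{\mu_t}^2\Big).
\]
Integrating over $t$ and using \eqref{debruijn} and \eqref{energy} completes the proof. \qed

\subsection{Proof of Theorem \ref{upper.thm}}

In this subsection, $C$ and the constants in $O(\cdot)$ depend only on $\kappa_0$. Let $D=\binom{p+2k}{2k}$. For $c_1\le1/e$ we have $K\le\log n\le p$ and $p/K\le(p/\log n)^2$. Hence
\[
\log D\le2k\log(2ep/k)\le2c_0\big(2+\log(2e/c_0)\big)\log n .
\]
Choose $c_0$ small and then $C_1$ large. Since $K\ge C_1$, we may assume that $n$ is large and that
\begin{equation}\label{choice}
k\ge\max(1,c_0K/2),\qquad Dk^2C_0^{2k}\le n^{0.01},\qquad p\le n^{0.01}.
\end{equation}

\emph{Step 1: Standardization.} An affine change of the data changes $\hat\mu$ only by an orthogonal transformation. So $\hat\cH-\cH(f)$ is affine invariant, and we may assume that $f$ has mean zero and identity covariance. The covariance bounds then give $I\preceq\Sigma\preceq\kappa I$ in \eqref{class}, so $\kappa^{-1}I\preceq\nabla^2V\preceq\kappa I$. Let
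\[
\delta=\sup\Big\{\Big|\frac1n\sum_iQ(X_i)-\E Q(X)\Big|:Q\in\cP_{2k},\ \E Q(X)^2\le1\Big\}.
\]
Expanding in an orthonormal basis gives $\E\delta^2\le D/n$. So $\delta\le n^{-0.45}$ except with probability $n^{-0.09}$, and we work on this event. On it, $|\bar X|\le\delta$, and Lemma \ref{CW.lem} gives $\|\hat\Sigma-I\|_{\rm op}\le C\delta$.

Fix the data. Let $\mu$ be the law of $Y=\hat\Sigma^{-1/2}(X-\bar X)$ for an independent $X\sim f$. Its potential has Hessian between $b^{-1}I$ and $bI$, where $b=\kappa(1+C\delta)$. Since $\cP_{2k}$ is affine invariant,
\begin{equation}\label{emp}
\Big|\int Q\,d(\hat\mu-\mu)\Big|\le\delta\|Q\|_\mu\quad\text{for all }Q\in\cP_{2k}.
\end{equation}
A change of variables gives
\begin{equation}\label{identity}
\cH(f)=\frac p2\log(2\pi e)+\frac12\log\det\hat\Sigma-\KL(\mu\|\gamma)+\frac12\Big(\int|y|^2d\mu-p\Big).
\end{equation}
Expanding $\hat\Sigma^{-1}$ to first order,
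\begin{equation}\label{param}
\int|y|^2d\mu-p=\tr\hat\Sigma^{-1}-p+\bar X^T\hat\Sigma^{-1}\bar X=-\frac1n\sum_i(|X_i|^2-p)+O(p\delta^2).
\end{equation}
The Poincar\'e inequality gives $\Var|X|^2\le4\kappa p$. So the average in \eqref{param} is at most $Cx\sqrt{p/n}$ in absolute value, except with probability $x^{-2}$.

Let $B=\|\xi_0\|_\mu^2$, with $\xi_0$ defined from $\mu$. The mean of $\xi_0$ is $-\int y\,d\mu$, which has norm $O(\delta)$. By the Poincar\'e inequality,
\begin{equation}\label{B}
B\le C\big((b-1)^2p+\delta^2\big)\le C\big((\kappa-1)^2p+p\delta^2\big).
\end{equation}

\emph{Step 2: Sampling error in $I_k$.} Write $\ell_t(P)=\int(\dv P-y\cdot P)\,d\mu_t$, and define $\hat\ell_t$ in the same way from $\hat\mu$. Then
\[
I_k(t;\mu)^{1/2}=\sup_{P\in\cP_k^p}\frac{\ell_t(P)}{\|P\|_{\mu_t}},
\]
and similarly for $\hat\mu$. The semigroup preserves $\cP_k$, and
\[
T_t(\dv P-y\cdot P)=e^{-t}(\dv T_tP-y\cdot T_tP).
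\]
Hence $\ell_t(P)=e^{-t}\ell_0(T_tP)$, and likewise for $\hat\ell_t$. Jensen's inequality gives $\|T_tP\|_\mu\le\|P\|_{\mu_t}$. The same argument applies from any starting time. Thus $e^{2t}I_k(t;\mu)$ is nonincreasing and is at most $B$.

Let $\beta_j$ be the best constant in $\|\partial_iQ\|_\mu\le\beta_j\|Q\|_\mu$, over $Q\in\cP_j$ and all $i$. Let $V_0$ be the potential of $\mu$. The functions $\partial_iV_0$ and $y_i$ are $b$-Lipschitz and have bounded means, so their $L^4(\mu)$ norms are at most $C$. From
\[
\|\partial_iQ\|_\mu^2=\int Q\,(\partial_iV_0\,\partial_iQ-\partial_i^2Q)\,d\mu
\]
and Lemma \ref{CW.lem}, we get $\beta_j\le CC_0^j+\beta_{j-1}$, with $\beta_0=0$. Consequently,
\[
\|\dv P-y\cdot P\|_\mu\le CkC_0^k\sqrt p\,\|P\|_\mu\quad\text{for }P\in\cP_k^p .
\]
Put $\epsilon=n^{-0.4}$. By \eqref{choice} and \eqref{emp},
\[
|\hat\ell_t(P)-\ell_t(P)|\le\epsilon e^{-t}\|P\|_{\mu_t}.
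\]
Next apply \eqref{emp} and Lemma \ref{CW.lem} to the squares of the components of $y\mapsto P(e^{-t}y+\sqrt{1-e^{-2t}}z)$, and average over $z\sim\gamma$. This gives
\[
\big|\|P\|_{\hat\mu_t}^2-\|P\|_{\mu_t}^2\big|\le\epsilon\|P\|_{\mu_t}^2 .
\]
The last two displays imply $|I_k(t;\hat\mu)^{1/2}-I_k(t;\mu)^{1/2}|\le C\epsilon e^{-t}(\sqrt B+1)$. Since $\epsilon\le k^{-2}$,
\begin{equation}\label{sampling}
|I_k(t;\hat\mu)-I_k(t;\mu)|\le Ce^{-2t}\big(\epsilon B+\epsilon\sqrt B+\epsilon^2\big)\le Ce^{-2t}\Big(\frac B{k^2}+k^2\epsilon^2\Big).
\end{equation}

\emph{Step 3: Conclusion.} By the monotonicity in Step 2, the Riemann sum $n^{-1}\sum_{j\le n^2}I_k(j/n;\mu)$ differs from $\int_0^\infty I_k(t;\mu)\,dt$ by at most $2B/n\le2B/k^2$. Theorem \ref{moment.thm}, \eqref{B} and \eqref{sampling} now give
\[
\Big|\KL(\mu\|\gamma)-\frac1n\sum_{j=1}^{n^2}I_k\Big(\frac jn;\hat\mu\Big)\Big|\le C\Big(\frac{(\kappa-1)^2p}{k^2}+n^{-3/4}\Big).
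\]
Combining this with \eqref{identity} and \eqref{param} proves the theorem, and also the remark that follows it. \qed

\subsection{Proof of Theorem \ref{lower.thm}}

All constants in this subsection are absolute. Taking $c_1$ small forces $p$ and $n$ to be large.

The term $\sqrt{p/n}$ comes from the two-point argument of \cite{CLZ}. Compare $\cN(0,I)$ with $\cN(0,(1+s)I)$ for $s=0.1/\sqrt{np}$. The entropies differ by at least $ps/4$, while the two $n$-sample laws have Kullback--Leibler divergence at most $nps^2/4$.

For the other term, put
\[
m=\lfloor p/2\rfloor,\qquad q=\lceil8K\rceil,\qquad\eta=\frac{\kappa-1}{2\kappa},\qquad\beta=\frac{c_2\eta}q,
\]
where $c_2\le1$ is fixed below. We shall prove a lower bound of $m\beta^2/16$. We may assume $m\beta^2\ge\sqrt{p/n}$, since otherwise the first bound suffices. We work in $\R^m\times\R^m$; if $p$ is odd, append an independent standard normal coordinate.

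\emph{Step 1: A random shear looks Gaussian.} For $x\ne0$ in $\R^m$, let $\Psi(x)=(x/|x|)^{\otimes q}$, a unit vector in $\R^{m^q}$. Let $A$ be an $m\times m^q$ matrix of independent standard normal entries, and set $g(x)=A\Psi(x)$. Let $\nu_A$ be the law of $(X,Z+\beta g(X))$, where $X,Z\sim\cN(0,I_m)$ are independent. At $z=(x,y)$ its density is
\[
(2\pi)^{-m}e^{-|z|^2/2-U(z)},\qquad U(x,y)=-\beta\,y\cdot g(x)+\tfrac12\beta^2|g(x)|^2 .
\]
A shear preserves volume, so $\cH(\nu_A)=m\log(2\pi e)$. The Gaussian law $\nu_*=\cN(0,I_m)\otimes\cN(0,(1+\beta^2)I_m)$ satisfies
\begin{equation}\label{gap}
\cH(\nu_*)-\cH(\nu_A)=\frac m2\log(1+\beta^2)\ge\frac{m\beta^2}4 .
\end{equation}

Consider $n$ observations $(X_i,Y_i)$ from the mixture $\E_A\nu_A^{\otimes n}$. Given $X_1,\dots,X_n$, the $m$ rows of the matrix $(Y_1,\dots,Y_n)$ are independent $\cN(0,I_n+\beta^2\Gamma)$ vectors. Here $\Gamma_{ij}=(\theta_i\cdot\theta_j)^q$ and $\theta_i=X_i/|X_i|$. The matrix $\beta^2(\Gamma-I_n)/(1+\beta^2)$ has eigenvalues at least $-1/2$, and $s-\log(1+s)\le s^2$ for $s\ge-1/2$. Therefore
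\[
\KL\big(\E_A\nu_A^{\otimes n}\,\big\|\,\nu_*^{\otimes n}\big)\le m\,\E\|\Gamma-I_n\|_F^2\le mn^2\,\E(\theta_1\cdot\theta_2)^{2q}\le mn^2\Big(\frac{2q}m\Big)^q .
\]
For small $c_1$ we have $m/(2q)\ge p/(54\log n)\ge(p/\log n)^{1/2}$. So $(2q/m)^q\le n^{-4}$, and by Pinsker's inequality,
\begin{equation}\label{TV}
\mathrm{TV}\big(\E_A\nu_A^{\otimes n},\nu_*^{\otimes n}\big)\le n^{-1/2}.
\end{equation}
The law $\nu_A$ is not log-concave. The next three steps replace it by a nearly identical member of $\cF_{2m}(\kappa)$.

\emph{Step 2: Local bounds.} Let $r=\frac1{100}\sqrt{m/q}$, which is at least $1$ when $c_1$ is small. The map $\Psi$ extends holomorphically as $w^{\otimes q}/(w\cdot w)^{q/2}$ to complex vectors $w=w_1+iw_2$ with $|w_2|<|w_1|$. There
\[
|\Psi(w)|\le\Big(\frac{|w_1|^2+|w_2|^2}{|w_1|^2-|w_2|^2}\Big)^{q/2}.
\]
This is at most $2$ within distance $3r$ of any real $x$ with $|x|\ge\sqrt m/4$. At such $x$, Cauchy's estimates give $|D^j\Psi(x)[v_1,\dots,v_j]|\le Cr^{-j}$ for $j\le3$ and unit vectors $v_i$.

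Fix $x$ with $|x|\ge\sqrt m/2$, and fix $j\in\{0,1,2\}$. Consider the centered Gaussian process
\[
r^j\,e\cdot D^jg(x')[v_1,\dots,v_j],
\]
indexed by $x'$ with $|x'-x|\le4r$ and by vectors $e,v_i$ in the unit ball. It has bounded variance. It is also $C$-Lipschitz in $L^2$ as a function of $((x'-x)/r,e,v_1,\dots,v_j)$, which ranges over a set of bounded diameter in dimension at most $4m$. By Dudley's bound and Gaussian concentration \cite{Ver}, its supremum is at most $C_2\sqrt m$ with probability at least $1-e^{-m}$.

Call $x$ good if $|x|\ge\sqrt m/2$ and these three suprema are at most $C_2\sqrt m$. Let
\[
G=\{(x,y):x\text{ is good},\ |y|\le(2+C_2)\sqrt m\}.
\]
Fubini's theorem and chi-square tail bounds give $\E_A\nu_A(G^c)\le e^{-2c_3m}$ for some $c_3>0$. Put $\delta=e^{-c_3m}$, and call $A$ admissible if $\nu_A(G^c)\le\delta$. By Markov's inequality, $A$ is admissible with probability at least $1-\delta$. Taking $c_1$ small, we may assume $\delta\le n^{-2}$.

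\emph{Step 3: Restoring convexity.} Fix an admissible $A$, and let $G^+$ be the closed $r$-neighborhood of $G$. Within distance $2r$ of $G^+$ we have
\[
|y|+|g|\le C\sqrt m,\qquad\|Dg\|_{\rm op}\le C\sqrt q,\qquad\|D^2g\|_{\rm op}\le Cq/\sqrt m .
\]
On that region, with $M=C\beta q$, it follows that
\[
|U|\le Mr^2,\qquad|\nabla U|\le Mr,\qquad\|\nabla^2U\|_{\rm op}\le M .
\]
So $(U,\nabla U)$ satisfies the hypothesis of Lemma \ref{ext.lem} on $G^+$. For $|z-z'|\le2r$ this follows from Taylor's formula, and otherwise from the first two bounds.

If $c_2$ is small enough, the extension $\tilde U$ has an $\eta$-Lipschitz gradient. Let $\tilde\nu_A$ have density proportional to $e^{-|z|^2/2-\tilde U(z)}$. Its potential has Hessian between $(1-\eta)I$ and $(1+\eta)I$. Since $(1+\eta)/(1-\eta)\le\kappa$, this density belongs to $\cF_{2m}(\kappa)$. Since $\eta\le1/2$, its Poincar\'e constant is at most $2$.

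\emph{Step 4: The modification is negligible.} On $G^+$ we have $\tilde\nu_A=\vartheta\nu_A$ for some constant $\vartheta>0$. Hence $\tilde\nu_A(G^+\setminus G)\le2\delta\,\tilde\nu_A(G)$. Apply the Poincar\'e inequality under $\tilde\nu_A$ to $h(z)=(1-\mathrm{dist}(z,G)/r)_+$:
\[
\tilde\nu_A(G)\big(1-\tilde\nu_A(G^+)\big)\le\Var(h)\le\frac2{r^2}\,\tilde\nu_A(G^+\setminus G)\le4\delta\,\tilde\nu_A(G).
\]
Thus $\tilde\nu_A(G^+)\ge1-4\delta$. It follows that $\vartheta=1+O(\delta)$ and $\mathrm{TV}(\tilde\nu_A,\nu_A)\le C\delta$.

Under each of the two laws, the log density has variance at most $Cm$. For $\nu_A$, it is a constant minus half a $\chi^2_{2m}$ variable. For $\tilde\nu_A$, with potential $\tilde V$, we have $\Var(\tilde V)\le2\E|\nabla\tilde V|^2=2\E\Delta\tilde V\le6m$. By the Cauchy--Schwarz inequality, conditioning on $G^+$ changes either mean log density by $O(\sqrt{m\delta})$. The two conditional laws coincide, and on $G^+$ the log densities differ by $\log\vartheta$. Therefore
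\[
|\cH(\tilde\nu_A)-\cH(\nu_A)|\le C\sqrt{m\delta}\le\frac{C\sqrt p}n\le\frac{m\beta^2}8 .
\]
By \eqref{gap}, $\cH(\nu_*)-\cH(\tilde\nu_A)\ge m\beta^2/8$ for every admissible $A$.

\emph{Step 5: Testing.} Suppose that $\tilde\cH$ has error less than $m\beta^2/16$ with probability greater than $2/3$, throughout the class. Consider the event
\[
\big\{\tilde\cH\le\cH(\nu_*)-m\beta^2/16\big\}.
\]
It has probability less than $1/3$ under $\nu_*^{\otimes n}$. For each admissible $A$, it has probability greater than $2/3$ under $\tilde\nu_A^{\otimes n}$, and hence at least $2/3-Cn\delta$ under $\nu_A^{\otimes n}$. Averaging over $A$ contradicts \eqref{TV}. Since $m\beta^2\ge c(1-1/\kappa)^2p/K^2$, the theorem follows. \qed

\end{document}
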